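\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[headings]{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cT}{\mathcal T}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}\newcommand{\cU}{\mathcal U}\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}
\newcommand{\g}{\mathfrak g}\newcommand{\fu}{\mathfrak u}\newcommand{\fq}{\mathfrak q}\newcommand{\fr}{\mathfrak r}
\newcommand{\HH}{\mathbf H}\newcommand{\N}{\mathrm N}\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
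\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sh}{sh}\DeclareMathOperator{\vol}{Vol}\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[Shapes of sextic extensions]{The Equidistribution of Lattice Shapes in Sextic Extensions of a Number Field: Power Savings and Squarefree Discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every number field $k$, we prove that the shapes of the $S_6$-sextic extensions of $k$, ordered by discriminant, are equidistributed with a power-saving error term. The result survives local conditions at infinitely many primes, and so holds for the extensions of squarefree discriminant. Over $\Q$, we also prove that the shapes of a sextic field and of its twin are independent.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a number field $k$ with integers $\OO$ and adeles $\A$, and let $K/k$ have degree $n$. At each archimedean place, the form $\sum_\sigma|\sigma(x)|^2$ induces a norm on the rank $n-1$ module $\OO_K/\OO$. The \emph{shape} $\sh(K)$ is the class of this normed module up to tensoring with normed modules of rank one. It is a point of
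$$\cS_{n-1}(k)=\PGL_{n-1}(k)\backslash\PGL_{n-1}(\A)/\mathbf K,$$
where $\mathbf K$ is the standard maximal compact subgroup. We give this space its locally symmetric metric and its Haar probability measure $\mu$. For $k=\Q$ it is the usual space of shapes of lattices.

For $S_n$-fields over $\Q$, equidistribution of shapes was proved by Terr \cite{Terr} when $n=3$, and by Bhargava and Harron \cite{BH} when $n\le5$; they conjectured it for all $n$. Hough \cite{Ho} saved a power in the cuspidal Weyl sums for quartic fields paired with their cubic resolvents, and Yifrach \cite{Yi} refined shapes to grids. These works rest on prehomogeneous vector spaces, as does the count of extensions of degree at most $5$ of a general number field \cite{BSW1}. In degree $6$, the best published bound we know for the number of fields of discriminant at most $X$ is $O(X^{61/32+\eps})$ \cite{BSW2}; see also \cite{An}.

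We treat degree $6$, over any base and in any family cut out by reasonable local conditions. For each place $v$ of $k$, let $\Sigma_v$ be a nonempty set of isomorphism classes of \'etale sextic $k_v$-algebras. Call $\Sigma=(\Sigma_v)$ \emph{acceptable} if, for almost all primes $p$, the set $\Sigma_p$ contains every algebra whose discriminant is not divisible by $p^2$. Let $\Sigma(X)$ be the set of isomorphism classes of sextic extensions $K/k$ with Galois group $S_6$, with $K_v\in\Sigma_v$ for all $v$, and with $\N\Disc(K/k)\le X$. Put
$$m_v=\sum_{K_v\in\Sigma_v}\frac{|\Disc K_v|_v}{\#\Aut K_v},\qquad
c_\Sigma=\frac12\Res_{s=1}\zeta_k(s)\prod_{v\mid\infty}m_v\prod_p\Bigl(1-\frac1{\N p}\Bigr)m_p,$$
where the discriminant is omitted for $v\mid\infty$.

\begin{theorem}\label{main}
Let $k$ be a number field and let $\Sigma$ be acceptable. There is $\delta>0$ such that, for every bounded Lipschitz function $\varphi$ on $\cS_5(k)$,
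$$\sum_{K\in\Sigma(X)}\varphi(\sh K)=c_\Sigma X\int\varphi\,d\mu+O_{k,\Sigma}\bigl((\|\varphi\|_\infty+\operatorname{Lip}\varphi)X^{1-\delta}\bigr).$$
\end{theorem}

The constant $c_\Sigma$ is the one predicted in \cite{Bmass}. Taking $k=\Q$ and prescribing only the signature gives the case $n=6$ of the conjecture in \cite{BH}, with a rate. Conditions at infinitely many primes require a further idea, and give for example the following. The main term here was conjectured in \cite{Bsieve}.

\begin{corollary}
There are $\frac{19}{540\zeta(2)}X+O(X^{1-\delta})$ sextic number fields whose discriminant is squarefree and at most $X$ in absolute value. In each signature, their shapes are equidistributed.
\end{corollary}

(A field of squarefree discriminant has full symmetric Galois group.) The outer automorphism of $S_6$ attaches to $K$ a second sextic field $K'$ with the same Galois closure, its \emph{twin}.

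\begin{theorem}\label{twin}
Let $\Sigma$ be acceptable, and suppose that the class number of $k$ is prime to $5$. Then the pairs $(\sh K,\sh K')$, for $K\in\Sigma(X)$, become equidistributed in $\cS_5(k)^2$ with respect to $\mu\times\mu$.
\end{theorem}

The hypothesis on $k$ says that $\cS_5(k)$ is connected. We do not compute $\delta$. Our method is special to degree $6$, and the conjecture of \cite{BH} remains open for $n\ge7$.

In place of a prehomogeneous vector space we use the stack of $E_8$-bundles on the orbifold $[\PP^1/A_5]$. Borovik \cite{Bo} found an $A_5$ in $E_8$ with centralizer $S_6$, and Lusztig \cite{Lu} showed that it is the only $A_5$ with finite centralizer, up to conjugacy. One component of our stack therefore has generic stabilizer $S_6$. (Stacks of this kind appear in Yun's work on rigidity \cite{Yun}.) Hecke modifications then take over the role of reduction theory.

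In Section 2 we show that this stack parametrizes maximal sextic rings. In Section 3 we bound the number of fields whose lattices are skew. In Section 4 we count integral points in bounded regions with congruence conditions, by a mixing argument in the spirit of \cite{COU}. Section 5 gives a substitute for the geometric sieve of Ekedahl \cite{Ek,Bsieve}, which in Section 6 allows us to impose infinitely many conditions. In Section 7 we compute the main term and deduce Theorems \ref{main} and \ref{twin}.

\section{Preliminaries}

Let $G$ be the split group of type $E_8$, with Lie algebra $\g$. We identify roots and coroots, so that $(\alpha,\alpha)=2$ and $\sum_{\alpha>0}(\alpha,\lambda)\alpha=30\lambda$. Let $\alpha_1,\dots,\alpha_8$ be the simple roots, $\varpi_i$ the fundamental weights, $2\rho$ the sum of the positive roots, and $\theta=-\alpha_0$ the highest root.

Let $\cB$ be the stack of $G$-bundles on $\PP^1$. Over a field, a bundle with a trivial rational fiber is the bundle $\cE_\lambda$ induced from $\OO(1)$ by a dominant $\lambda$ \cite{RR}. The nontrivial bundles form an irreducible reduced divisor $\Theta=0$, with generic point $\cE_\theta$. The determinant of $R\Gamma(\ad(-1))$ is $\Theta^{60}$, and the anticanonical class of $\cB$ is $60\Theta$. We have $h^1(\ad\cE_\lambda(-1))=(2\rho,\lambda)$, which is at least $92$ unless $\lambda\in\{0,\theta\}$. Hence
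\begin{equation}\label{simple}
\text{if $\Theta$ has valuation $1$ on an arc, then the special fiber is $\cE_\theta$.}
\end{equation}

Let $\cF\to\cB$ be the bundle of triples of flags at $z_1=0$, $z_2=1$, $z_3=\infty$. A flag is an Iwahori level structure. Enlarging the Iwahori subgroup at $z_j$ to the minimal parahoric of $\alpha_i$ gives a $\PP^1$-fibration $\cF\to\cF_{j,i}$, for $0\le i\le8$. Now enlarge the three Iwahori subgroups to the maximal parahorics whose reductive quotients $M_1,M_2,M_3$ have types $D_8$, $A_8$, $A_4\times A_4$. This gives a stack $\cX$, carrying a torsor $\cP$ under $M=M_1\times M_2\times M_3$, and $\cF$ is the flag bundle of $\cP$. The fundamental group of $M$ has order $2\cdot3\cdot5$. These stacks are smooth and geometrically irreducible \cite{He,Yun}, and $\dim\cX=-248+360-(56+36+20)=0$. The determinant of the tangent complex $R\Gamma(\ad)[1]$ of $\cX$ thus has a canonical section $D$.

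In characteristic $0$, $\cX$ is the stack of $G$-bundles on the orbifold line $\mathcal C$ with points of orders $2,3,5$, such that the inertia generators have centralizers $M_1,M_2,M_3$ \cite{BS}. We have $\mathcal C_\C=[\PP^1/A_5]$. By Kac's classification, these are the only classes of orders $2,3,5$ with centralizers of dimensions at most $120,80,48$.

Call an algebra \emph{curvilinear} if it is geometrically generated by one element. The stack $\cA$ of curvilinear sextic algebras is smooth of dimension $0$. Let $\cA^1\subset\cA$ consist of the algebras with at least five geometric points. The twin of the universal \'etale algebra extends over $\cA^1$ by normalization. Since $M_3$ maps to $\PGL_5\times\PGL_5$, there are two $\PP^4$-bundles on $\cX$, each defined up to duality.

\begin{theorem}\label{par}
There is a sextic algebra $R$ on $\cX_\Q$ with discriminant $D$, which identifies the locus where $R$ is curvilinear with $\cA$. The preimage $\cX^1$ of $\cA^1$ has complement of codimension $2$. The first $\PP^4$-bundle is $\PP(R/\OO)$. Over $\cX^1$ the second is $\PP(R'/\OO)$, where $R'$ is the twin.
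\end{theorem}

\begin{proof}
\emph{The open point.} The group $G(\C)$ contains $A_5\times S_6$, where $A_5$ has centralizer $S_6$ and $A_6$ has finite centralizer \cite{Bo,CG}. By \cite[Lemma 1.3]{Lu}, the centralizers of elements of orders $2,3,5$ in this $A_5$ have dimensions adding to $248$. So it defines a point of $\cX$, whose tangent complex is acyclic. Thus $\cX_\C$ has an open point $\cX^0\cong BS_6$. The same formula shows that every point of $\cX$ with trivial pullback to $\PP^1$ is open. Hence the complement of $\cX^0$ is the divisor on which the pullback is nontrivial.

The mass formula for $\cB$ \cite{Ha} and the two flag fibrations of $\cF$ give, with $t=1/p$,
\begin{equation}\label{mass}
\#\cX(\mathbb F_p)=\prod_d\frac{(1-t^d)^2}{1-t^{d-1}}\prod_e\frac1{1-t^e}=\frac1{1-t}+2t^2+O(t^3).
\end{equation}
Here $d$ and $e$ run over the degrees of the Weyl groups of $G$ and $M$. As $\cX^0$ has mass $1$, the Lang--Weil estimate shows that the boundary divisor is geometrically irreducible.

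\emph{A quintic chart.} Let $\varpi$ be the fundamental weight with $(\varpi,\theta)=5$. The graded pieces $\g_0,\dots,\g_5$ have dimensions $40,40,30,20,10,4$, and $(G_0,\g_1)$ is the space $\C^4\otimes\wedge^2\C^5$. The bundle induced by $\varpi$ from the canonical bundle $\Omega$ of $\mathcal C$ has local centralizers of dimensions $120,80,48$, so lies in $\cX$. Its adjoint bundle is $\bigoplus\g_j\otimes\Omega^j$. The icosahedral group has no nonconstant invariant binary form of degree below $12$, so $H^0=\g_0$ and $H^1=\g_1$. Deforming this bundle inside the parabolic with Lie algebra $\g_{\ge0}$ gives a map $[\g_1/G_0]\to\cX$. It is injective on stabilizers and \'etale at $0$, hence \'etale everywhere by scaling.

We use the following facts from \cite{WY,BIV}. The ring of relative invariants of $\g_1$ is generated by the irreducible quintic discriminant, of degree $40$. The generic stabilizer is $S_5$, and the monodromy around the discriminant is a transposition. Projectively, $S_5$ acts on $\C^4$ and $\C^5$ as on a quintic algebra and its sextic resolvent, modulo scalars.

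On the chart, $D=\det(\g_0\to\g_1)$ has degree $40$. So $D$ is reduced. We label $S_6$ so that this $S_5$ fixes a letter; the boundary monodromy $\sigma$ is then a transposition. Its class is Galois stable and is moved by the outer automorphism, so $\cX^0\cong BS_6$ over $\Q$. The two maps $S_6\to\PGL_5$ lift to $\SL_5$, since $H^2(S_6,\mu_5)=0$. Their restrictions to $S_5$ show that they are the standard representation and its twin, up to sign.

On the chart, the determinant of $R\Gamma(\PP^1,\ad(-1))$ for the pulled-back bundle has degree $4\sum_{j>0}j^2\dim\g_j=2400$. Thus, on all of $\cX$,
\begin{equation}\label{sixty}
\text{the pullback of $\Theta$ under $\cX_\C\to\cB_\C$, $E\mapsto E|_{\PP^1}$, is $D$.}
\end{equation}

\emph{The boundary.} Let $E_0$ be a general boundary point, so that $h^0(\ad)=h^1(\ad)=1$. By \eqref{simple} and \eqref{sixty}, its pullback is $\cE_\theta$. Since $A_5$ is finite, $E_0$ reduces to the Levi subgroup $\mathbb G_m\cdot E_7$. The space $H^1(\PP^1,\ad\cE_\theta)$ is a line, coming from the root $-\theta$. So a versal deformation $E_u$, $u\in\A^1$, has structure group $\SL_2\cdot E_7$, and its $\SL_2$-part is $u$ times the extension $0\to\OO(-1)\to\OO^2\to\OO(1)\to0$. The cocharacter $\theta(s)$ scales $u$ by $s^{\pm2}$. Hence $\sigma=\theta(-1)$, whose centralizer is $\SL_2\cdot E_7$. The image of $A_5$ in $\PGL_2$ is icosahedral and has trivial centralizer. Therefore the centralizer $\langle\sigma\rangle\times S_4$ of $\sigma$ in $S_6$ lies in $E_7$ and acts on the whole family. This gives $\Aut E_0=\mathbb G_m\times S_4$. Extending the sextic algebra by normalization thus identifies the open substack $\cX^1=\cX^0\cup\{E_0\}$ with $\cA^1$.

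After the base change $u=s^2$, the $M_3$-torsor of $E_u$ arises from a constant one by a cocharacter of squared length $2$, with value $\sigma$ at $-1$. On the two five-dimensional spaces, $\sigma$ has eigenspaces $V^+,V^-$ of dimensions $(4,1)$ and $(2,3)$. Weights on different eigenspaces differ by odd integers. So the two components of the cocharacter have squared lengths at least $4/5$ and $6/5$. Equality must hold, and each lattice is homothetic to $V^+\oplus s^{\pm1}V^-$. This is the normalization modulo $\OO$, or its dual. We have thus identified the two $\PP^4$-bundles on $\cX^1$.

Locally on $\cX$, it follows that $R/\OO$ agrees outside codimension $2$ with a vector bundle twisted by a line bundle. So $R=\OO\oplus R/\OO$ extends to a vector bundle on $\cX$. The multiplication extends by Hartogs' theorem, and the discriminant is $D$. For the remaining points we need an extension lemma of Uhlenbeck type.

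\begin{lemma}\label{ext}
Let $B$ be a smooth complex surface with local coordinates $u,t$ at a point $0$. A map $B\setminus\{0\}\to\cX$ extends to $B$ if the divisor of $D$ meets $t=0$ at $0$ with multiplicity $\nu\le11$.
\end{lemma}

\begin{proof}
Let $\cE$ be the reflexive extension of the adjoint bundle to $\PP^1\times B$. It is locally free outside a finite $A_5$-stable set $Z\subset\PP^1\times\{0\}$. Off $Z$ the bracket extends and the Killing form stays nondegenerate, so we have an equivariant bundle under $G=\Aut\g$. The restriction $\cE'$ to $t=0$ is torsion-free, and $\cE'^{**}/\cE'$ has support $Z$. Its length is at most that of $H^1(\cE'(-1))$ at $0$, which is $60\nu$ by \eqref{sixty}.

Take a small ball in $\{t=0\}$ around a point of $Z$. Trivialize the $G$-bundle $\cE'^{**}$ on it, and extend the trivialization on the boundary sphere to small $t$. The second Chern class of $\cE$ on the ball, relative to this trivialization, is independent of $t$. At $t=0$ it is the local length. At $t\ne0$ it is $c_2$ of the adjoint bundle of a $G$-bundle on $S^4$, so it is divisible by the Dynkin index $60$. Hence $\#Z\le\nu\le11$. Every orbit of $A_5$ on $\PP^1$ has at least $12$ points, so $Z$ is empty.
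\end{proof}

Apply the lemma to transversal slices at the two points of codimension $2$ in $\cA$, namely a triple point and two double points. We obtain two points at which the map from the curvilinear locus $\cX^c$ to $\cA$ is smooth. There the relative tangent complex has two terms and is acyclic in codimension $1$, so the map is \'etale. Now $\cX^1$ has mass $1/(1-t)$, so by \eqref{mass} these points account for all components of codimension $2$ in $\cX\setminus\cX^1$. Thus the relative tangent complex of $\cX^c\to\cA$ is acyclic outside codimension $3$. It is perfect of amplitude $[-1,1]$, so it is acyclic by the acyclicity lemma and the Auslander--Buchsbaum formula. Hence $\cX^c\to\cA$ is \'etale.

On the smooth stack $\cX^c\times_\cA\cX^c$, the two bundles are isomorphic outside codimension $2$, hence everywhere. So the map is an open immersion. Finally, Lemma \ref{ext} applies to the family $x^6+tx+u$, with $\nu=5$. The image therefore contains $\C[x]/(x^6)$, and so is all of $\cA$.
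\end{proof}

Over a field of characteristic $0$, the $M$-torsor of every \'etale sextic algebra is trivial. Indeed, monic polynomials give a map $\A^6\to\cX$, and $M$-torsors on a line are constant \cite{RR}. So all algebras have the same torsor. Some rational point of $\cX^0$ lifts to $\cF$, since rational triples of flags in the trivial bundle are dense, and its torsor is trivial.

Fix an open substack $\cU\subset\cB$ of finite type containing $\cE_\theta$ and the images of all points of $\cF$ above $\cA$. A \emph{model} is an integral point of the image of $\cF|_\cU$ in $\cX$. We fix a finite set $S$ of places containing those above $30\infty$ and the exceptional primes of $\Sigma$. We take it so large that the ring $\OO_S$ of $S$-integers is principal and that all the above spreads out over $\OO_S$. For $p\notin S$, a maximal order is curvilinear, so it comes from exactly one model.

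The $\OO_p$-points of a smooth stack carry a canonical measure $\mu_p$, in which a residue class has mass $1/\#\Aut$. Since $D$ is the Jacobian of the orbit map, a model $E$ with $D(E)\ne0$ has
\begin{equation}\label{localmass}
\mu_p(E)=|D(E)|_p/\#\Aut E.
\end{equation}

\section{Cutting off the cusp}

A \emph{bounded family} of $k$-points on a stack of finite type is a set of points, each given with an extension over $\OO_p$ for $p\notin S$ and a lift to a fixed compact subset of an atlas for $v\in S$. Here $S$ may be enlarged. Bounded families push forward, and they lift along proper representable maps. On such a family a vector bundle gives normed lattices, and a morphism of bundles gives maps of bounded norm. Subspaces and quotients carry the induced norms.

In this section $\deg$ denotes the Arakelov degree (minus the logarithm of the covolume) \emph{divided by $\log X$}. We suppress errors $O(1/\log X)$, which also absorb any enlargement of $S$. Thus a bounded bijection does not decrease degree. In a lattice $\Lambda$ of rank two, the tangent space to $\PP(\Lambda)$ at a line $L$ has degree $\deg\Lambda-2\deg L$. Minkowski's theorems give three facts, uniformly in $\Lambda$. The least tangent degree is at most $0$. The tangent degrees of two distinct points have sum at least $0$. For $a\ge0$, there are $O(X^a)$ points of tangent degree at most $a$.

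The \'etale sextic algebras $K$ with $\N\Disc K\le X$ form a bounded family in $\cX$, via their maximal orders. Let $y\in\cF(k)$ vary in a bounded family, with image $x\cong\cE_\lambda$ in $\cB$. Define vectors $\xi_j$ by requiring the root line $\alpha$ of the flag at $z_j$ to have degree $(\alpha,\xi_j)$. Put $\zeta=\max|\xi_j|$, and define $c$ by $\deg\det T_\cB=60c$. The tangent space $\cT_{\rm fl}$ of $\cF/\cB$ has degree $-\sum_j(2\rho,\xi_j)$, and that of $\cF/\cF_{j,i}$ has degree $-(\alpha_i,\xi_j)$.

Above $K$, choose $y_0\in\cF(k)$ minimizing $\deg T_{\cF/\cX}$. Each $\xi_j$ is then dominant for $M_j$. We call $s(K)=\zeta(y_0)$ the \emph{skewness} of $K$. For an absolute $\kappa>0$ we have $\deg T_{\cF/\cX}\le-\kappa s(K)$. Also $s(K)\ll1$, and hence $|c(y_0)|\ll1$. Indeed, over $BS_6$ the adjoint bundle of $\cP$ embeds in a sum of tensor powers of $R$, and the embedding extends over $\cA$ after multiplication by a power of $D$.

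\begin{theorem}\label{cusp}
There are $O_\eps(X^{1+\eps})$ \'etale sextic algebras with $\N\Disc\le X$. For each $\eta>0$ there is $\delta>0$ such that only $O(X^{1-\delta})$ of them are $S_6$-fields with $s(K)\ge\eta$.
\end{theorem}

We prove this by a descent. Suppose that $y$ has tangent degree $a>0$ in a fiber of $\cF\to\cF_{j,i}$. A \emph{step} replaces $y$ by the point of that fiber of least tangent degree $b$, so $-a\le b\le0$. Line bundles of degree $0$ on the fibers descend to $\cF_{j,i}$. It follows that $\xi_j$ becomes $\xi_j+\frac{a-b}2\alpha_i$, and that the other two vectors are unchanged. Hence $|\xi_j|^2$ drops by $(a^2-b^2)/2$. Moreover $c$ drops by $(a-b)/2$ if $i=0$, and is otherwise unchanged.

A \emph{gallery} is a sequence of steps from $y_0$, with degrees $a_t,b_t$. Its length will be bounded independently of $X$. Let $\cT$ be the tangent space to the variety of all sequences of the same type above $K$, with $y_0$ also varying. It is filtered by $T_{\cF/\cX}$ and by lines of degrees $b_t$. Therefore
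\begin{equation}\label{neg}
\deg\cT\le-\kappa s(K),\quad\text{and every subspace of $\cT$ has degree at most $0$.}
\end{equation}

From now on $x,\lambda,c,\xi_j$ refer to the end of the gallery. Put $\cN=H^1(\ad x)$. Let $\g_{>i}\subset\ad x$ be the sum of the line bundles of degree greater than $i$. Fix $j$, and filter $H^0(\ad x(-1))$ by order of vanishing at $z_j$, with graded pieces $\Gamma_0,\Gamma_1,\dots$. The leading coefficient is a bounded bijection from $\Gamma_i$ to the fiber of $\g_{>i}$. By Serre duality, $60c\ge-2\deg H^0(\ad x(-1))$; the difference is the contribution of torsion in $H^1$. So, if $\xi_j'$ is the vector attached to a flag refining the filtration $(\g_{>i})$ at $z_j$, then
\begin{equation}\label{HN}
-30c\le\sum_{i\ge0}\deg\Gamma_i\le30(\lambda,\xi'_j).
\end{equation}

\begin{lemma}\label{count}
Consider a set of algebras $K$, each with a gallery of bounded length at whose end $(\alpha_i,\xi_j)\ge-\eps$ for all $j$ and $1\le i\le8$. Suppose that
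$$\deg\cT-\deg\cT_{\rm fl}-\deg\cN\le e$$
for each of them. Then the set has $O(X^{1+e+C\eps})$ elements, with $C$ absolute.
\end{lemma}

\begin{proof}
At the cost of a power of $\log X$, fix the type of the gallery, $\lambda$, the $a_t$, and $\chi=60c-\deg\cN$. Each step changes $\deg\det T_\cF$ by $b_t-a_t$. Hence
\begin{equation}\label{book}
\chi+\sum a_t=\log_X\N\Disc K+\deg\cT-\deg\cT_{\rm fl}-\deg\cN\le1+e.
\end{equation}

Write the relevant open part of $\cB$ as $[U/\GL_r]$, with $U$ a smooth variety. Let $u\in U(k)$ lie above $\cE_\lambda$, with orbit $O$ and connected stabilizer $H$. The bundle $x$ with its local data gives $g\in H(k)\backslash\GL_r(\A)$ such that $g^{-1}u$ lies in a fixed compact set $\Omega_S\times\prod U(\OO_p)$. For the norms given by $g$, the degree of $T_uO$ is $\chi$. So $X^{-\chi}$ is the Jacobian of the orbit map. Thus $X^{-\chi}dg$ is comparable to the product of right Haar measure on $H(\A)$ and the measure induced on $O(\A)$ by the metrics of $U$.

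The induced measure is finite on $\Omega_S$. At $p\notin S$, give $O(\OO_p)$ measure $1$; then the other points of $O(k_p)\cap U(\OO_p)$ have measure $O(1/\N p)$. Both facts follow by projecting to coordinate planes, as in \cite[\S3]{Se}. The primes at which $x$ leaves $O$ divide the torsion of $H^1(\ad x)$. This torsion has order at most $X^{60c-\deg\cN+\deg H^0(\ad x)}=X^{O(1)}$, because $H^0$ embeds in a space of jets at $z_1$, while $\cN$ is a quotient of a space of polar parts there. So the integral over $O(\A)$ contributes a power of $\log X$.

Next, the numbers $(\varpi_i,\xi_1')$ are bounded above. For $(\alpha_i,\lambda)>0$ they are also bounded below, by \eqref{HN}. So the characters of $H$ have absolute values $X^{O(1)}$, and the integral over $H(k)\backslash H(\A)$ also contributes a power of $\log X$. The $g$ that occur, together with bounded neighborhoods of them, therefore fill a volume at most $X^{\chi+o(1)}$.

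Given $g$, there are $O(X^{C\eps})$ possible final flags. Indeed, one such flag filters each fundamental representation by lines of degree at most $(\varpi_i,\xi_j)+O(\eps)$, and any other gives a line of degree $(\varpi_i,\xi_j)$. There are then $O(X^{\sum a_t})$ ways to retrace the steps, and these determine $K$. The stabilizer of a gallery in $H(k)$ embeds in $\Aut K$, so each $K$ contributes $\gg1$ to the integral over $g$ of the number of galleries. Now apply \eqref{book}.
\end{proof}

\begin{lemma}\label{round}
There is an absolute $C_0$ with the following property. For each $L\ge1$ there is $\tau>0$ such that, from any point and for any $j$, some sequence of $O_L(1)$ steps at $z_j$ increases $|\lambda|$ by at most $L+C_0$ and either multiplies $|\xi_j|$ by at most $1-\tau$, or lowers $c$ by at least $(L-C_0)|\xi_j|$.
\end{lemma}

\begin{proof}
In the affine apartment, take a segment of length $L$ in the direction $\xi_j$, starting at a general point of the base alcove. The walls it crosses give a reduced word for an element $w$. Follow this word, making a step whenever the tangent degree is positive. The resulting Hecke modification has type bounded by $w(0)$. So for dominant $\varpi$ the number $(\varpi,\lambda)$, which is the top degree in the associated vector bundle, grows by at most $|\varpi||w(0)|$. Thus $|\lambda|$ grows by at most $|w(0)|\le L+C_0$.

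If every step had $b=-a$, then the steps would be reflections, and all the degrees $a$ along the word would be nonnegative. In that case $c$ would drop by $(w(0),\xi_j)=(L+O(1))|\xi_j|$. If the first alternative fails, then each step has $a+b\le\sqrt{a^2-b^2}\ll\sqrt\tau|\xi_j|$. By induction along the word, the true values of $\xi_j$ and $c$ then stay within $O_L(\sqrt\tau|\xi_j|)$ of the reflected ones. It suffices to take $\tau$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
A \emph{round} is an application of Lemma \ref{round} at a point with $|\xi_j|=\zeta$. Fix a large $R$, and perform $R$ rounds with $L=C_0+1$. Let $\zeta_r$ be the value of $\zeta$ after $r$ rounds.

\emph{Case 1: at the end $c\ge-1$.} Each round lowers $c$ by $\zeta$ or lowers $\sum|\xi_j|$ by $\tau\zeta$. So $\sum\zeta_r\ll1$, and $r\zeta_r\ll1/\log R$ for some $1\le r\le R$. Stop the gallery there. Then $\cN$ has rank $O(r)$. It is a quotient of a space of polar parts, which is filtered by lines of degree $O(\zeta_r)$. Hence $-\deg\cN-\deg\cT_{\rm fl}\le O(1/\log R)$. By \eqref{neg} and Lemma \ref{count}, for any $\eta\ge0$ the number of such $K$ with $s(K)\ge\eta$ is
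\begin{equation}\label{case1}
O(X^{1-\kappa\eta+O(1/\log R)}).
\end{equation}

\emph{Case 2: at the end $c<-1$.} By \eqref{HN} and Minkowski's theorem, $H^0(\ad x(-1))$ contains a line of degree at least $\delta_0\gg1/R$. After further steps, this section is still a meromorphic section. Its leading coefficient at $z_1$ spans a line of degree at least $\delta_0$. So $\zeta\ge\delta_0/2$ from now on.

Let $\eps>0$ be small in terms of $\delta_0$. Take $L$ large, and perform $R'$ further rounds. Only $O_{L,\delta_0}(1)$ of them can satisfy the first alternative of Lemma \ref{round}. For large $L$ and $R'$ we therefore reach
\begin{equation}\label{near}
-c\ge(1-\eps)|\lambda|\zeta.
\end{equation}
Finally, make steps with $i\ne0$ as long as some $(\alpha_i,\xi_j)<-\eps$. Each raises $(\rho,\xi_j)$ by at least $\eps/2$, so there are boundedly many. They preserve $x$ and \eqref{near}.

Now any line in the representation of highest weight $\varpi$ at $z_j$ has degree at most $(\varpi,\xi_j)+O(\eps|\varpi|)$. Comparing this with \eqref{HN} and \eqref{near} gives $(\lambda,\xi'_j)\ge(\lambda,\xi_j)-O(\eps|\lambda|)$, and
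\begin{equation}\label{align}
\xi_j=\zeta\frac\lambda{|\lambda|}+O(\sqrt\eps),\qquad
\sum_{i\ge0}\Bigl|\deg\Gamma_i-\sum_{(\alpha,\lambda)>i}(\alpha,\xi_j)\Bigr|\ll\eps|\lambda|.
\end{equation}

Let $\fr_j$ be the parabolic subalgebra containing the flag at $z_j$ whose Levi factor has the simple roots with $(\alpha_i,\xi_j)<\eps^{1/4}$. For each other $i$ we have $(\alpha_i,\lambda)\gg\eps^{1/4}|\lambda|$, and so $(\varpi_i,\xi_j')\ge(\varpi_i,\xi_j)-O(\eps^{3/4})$. In the $i$th fundamental representation, all lines but that of the flag have degree at most $(\varpi_i,\xi_j)-\eps^{1/4}+O(\eps)$. So the two flags give the same line. Thus $\fr_j$ contains the fiber of $\g_{\ge0}$, and hence the values of all global sections of $\ad x$.

Let $\cN'$ be $H^1$ of the sheaf of sections of $\ad x$ lying in $\fr_j$ at each $z_j$. By the last paragraph, $\cN'$ is an extension of $\cN$ by $\bigoplus\g/\fr_j$. Hence $\deg\cN'\ge\deg\cN+\deg\cT_{\rm fl}-O(\eps^{1/4})$. The stack of galleries is smooth over $\cF$ via the end point, and the tangent complex of $\cX$ at $K$ is acyclic. So the bounded map $\cT\to\cN'$ is onto. If $\mathcal K$ is its kernel, then
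\begin{equation}\label{ker}
\deg\cT-\deg\cT_{\rm fl}-\deg\cN\le\deg\mathcal K+O(\eps^{1/4}).
\end{equation}
Since $\deg\mathcal K\le0$, Lemma \ref{count} and \eqref{case1} prove the first assertion. For the second, we claim that $\deg\mathcal K\le-\kappa'\delta_0$ for all but finitely many $S_6$-fields, with $\kappa'>0$ absolute. Granting this, we choose $R$ in terms of $\eta$ using \eqref{case1}, and then $\eps$ in terms of $\delta_0$ using \eqref{ker}.

To prove the claim, let $\alpha_l$ maximize $(\alpha_l,\lambda)$, and let $Q$ be the corresponding maximal parabolic. The bundle $x$ has a canonical reduction to $Q$, with Lie algebra $\fq$, nilradical $\fu$ and Levi quotient $\mathfrak l$. The orbifold bundle $E$ of $K$ agrees with $x$ away from the $z_j$, so it inherits a reduction.

\emph{The map $H^1(\fu_E)\to H^1(\fq_E)$ is nonzero for all but finitely many $S_6$-fields.} Over $\C$, the reduction is an $A_5$-equivariant map $\psi:\PP^1\to G/Q$ of bounded degree. The space of such maps has tangent space $H^0(\ad E/\fq_E)=H^1(\fq_E)$. Where our map vanishes, this space injects into $H^1(\mathfrak l_E)$, so $\psi$ is isolated among the maps with the same Levi bundle. There are only countably many equivariant Levi bundles on $\PP^1$, because actions of finite groups are rigid. The exceptional $\psi$ thus form a countable constructible set, which is finite. They are all defined over one finite Galois extension $k'/k$. Unless $K\subset k'$, the Galois group of $K$ over $k'$ contains $A_6$. If $K$ had an exceptional reduction, then $A_6$ would fix $\psi$. It would then lie in a parabolic, hence in a Levi subgroup, contrary to the finiteness of its centralizer.

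For $t\in\cT$, let $\Psi_j(t)$ be the polar part at $z_j$ describing the motion of the final bundle. This is a bounded map $\cT\to z^{-m}\ad x/\ad x$ for some bounded $m$, where $z$ is a local coordinate.

\emph{Some $t\in\mathcal K$ has some $\Psi_j(t)$ nonzero modulo $\fq$.} Since $H^1(\fu_x)=0$, every class in $H^1(\fu_E)$ is represented by formal sections $u_j$ of $\fu_x$ at the $z_j$. Choose one with nonzero image in $H^1(\fq_E)$. Since $H^1(\ad E)=0$, we can write $u_j=e_j+Y$. Here $e_j$ is a formal section of $\ad E$, and $Y$ is a rational section regular away from the $z_j$. By our choice, $Y\notin\fq$. The $e_j$ act on galleries and give $t\in\cT$. Its image in $\cN'$ is the class of $(u_j)$, which is zero, so $t\in\mathcal K$. Moreover $\Psi_j(t)$ is the polar part of $-Y$. As $\ad x/\fq$ has no sections, $Y$ has a pole modulo $\fq$ at some $z_j$.

Fix this $j$. By \eqref{align} there is $i$ with $\frac12(\alpha_l,\lambda)\le i+1\le(\alpha_l,\lambda)$ for which $\deg\Gamma_i$ is within $O(\eps)$ of $\sum_{(\alpha,\lambda)>i}(\alpha,\xi_j)$. Up to $O(\sqrt\eps)$, the terms of this sum are the largest degrees in the root filtration of the fiber, and each is $\gg\delta_0$. Bounding the degrees of subspaces of $\Gamma_i$ by this filtration, we find that every rank one quotient of $\Gamma_i$ has degree at least $\kappa'\delta_0$. Multiplication by powers of $z$ maps $\Gamma_i$ boundedly onto each graded piece of $\g_{>i}/z^m\g_{>i}$. So every line in the dual of this last lattice has degree at most $-\kappa'\delta_0$. By Minkowski's theorem the same holds for every nonzero subspace. The residue pairing with $\Psi_j$ maps $\mathcal K$ boundedly to that dual, and the map is nonzero because $\g_{>i}\supset\fu=\fq^\perp$. With \eqref{neg}, this proves the claim.
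\end{proof}

\section{Counting, with congruence conditions}

From now on $C$ and $\delta$ denote positive constants which may change from line to line.

Let $J=G\ltimes\g$ be the group of first-order jets in $G$, and put $\HH=G\times G\times J$. Let $\cY\to\cU$ be the $\HH$-torsor of \emph{framings}, that is, trivializations over the divisor $z_1+z_2+2z_3$. The locus $\Theta\ne0$ is the affine variety $\cY^0=G\backslash\HH$. Let $\omega$ be its invariant gauge form, with Tamagawa normalization. For $p\notin S$ we have $\mu_p=|\Theta|_p^{60}|\omega|_p$.

A $k_S$-point has \emph{size} at most $T$ if its archimedean coordinates are at most $T$ and its other components lie in a fixed compact set. A function has \emph{complexity} $T$ if it is supported on such points, its supremum and Lipschitz constant are at most $T$, and it is invariant under a fixed open subgroup at the finite places of $S$. For a variable $t>0$, we ask that the support lie in $[1/T,T]$. We write $[G]=G(k)\backslash G(\A)$, and similarly $[\HH]$; both have volume $1$.

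Let $x=(x_p)_{p\notin S}$ be a collection of generically trivialized points of $\cU(\OO_p)$, with $\Theta(x)$ a nonzero ideal $n$ of $\OO_S$. Its integral framings form a coset $h\prod\HH(\OO_p)$. Let $n_1$ be the product of the primes exactly dividing $n$.

\begin{lemma}\label{mix}
If $\phi$ is a function on $[\HH]$ of complexity $T$ and of level $q$ outside $S$, then
$$\int_{[G]}\phi(gh)\,dg=\int_{[\HH]}\phi+O\bigl((T\N q)^C\N n_1^{-\delta}\bigr).$$
\end{lemma}

\begin{proof}
We absorb $\N q$ into $T$ and remove the primes of $q$ from $n_1$. Let $p\mid n_1$, with uniformizer $\pi$. By \eqref{simple}, $x_p$ is induced, through the subgroup $\SL_2$ of $\theta$, from $\pi$ times the extension $0\to\OO(-1)\to\OO^2\to\OO(1)\to0$. So we may take its local framings to be $\gamma(z)\varpi(\pi)$. Here $(\varpi,\theta)=\pm1$, and $\gamma(z)\in\SL_2$ carries a base line to the tautological line $\ell(z)$. The stabilizer in $\SL_2(\OO_p)$ of the lattice at $z_j$ is the Iwahori subgroup of $\ell_j=\ell(z_j)$. The three lines are distinct modulo $p$. Relative to the lattice at $z_3$, the jet part of $h_3$ is $\pi^{-1}e_p$ with $e_p$ a primitive root vector.

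Up to an error $1/T'$, the function $\phi$ is a sum of $(TT')^C$ products $\phi_1\phi_2\phi_3$, where $\phi_3$ is a trigonometric polynomial along $\g$ with frequencies of size at most $(TT')^C$. Taking $T'$ to be a small power of $\N n_1$, it suffices to treat one product. We use the uniform decay of matrix coefficients \cite{Oh,COU}: on $L^2_0([G])$, unit vectors fixed by distinct hyperspecial subgroups at each $p\mid d$ have inner product $O(\N d^{-\delta})$. This handles constant $\phi_3$. So assume $\int\phi_3=0$, and put $\phi'(g)=\phi_3(gh_3)$.

For $d\mid n_1$, let $P_d$ be the average over $\prod_{p\mid d}\SL_2(\OO_p)$. We claim that $\|P_d\phi'\|_2\ll T^C\N d^{-\delta}$. For the zero frequency this follows from the decay above, since only a proportion $1/(\N p+1)$ of $\SL_2(\OO_p)$ fixes $\ell_3$. For a frequency $\nu\ne0$, average first over a torus fixing $\ell_3$, which scales $e_p$ by squares. This gives a Gauss sum of size $O(\N p^{-1/2})$, unless $\nu$ is orthogonal to $e_p$ modulo $p$. If $\nu\not\equiv0$, that happens for a proportion $O(1/\N p)$ of the $G(\OO_p)$-conjugates of $e_p$. The primes with $\nu\equiv0$ have product of norm at most $T^C$. This proves the claim.

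The function $\phi_1(gh_1)\phi_2(gh_2)$ is invariant under the torus $A_p\subset\SL_2(\OO_p)$ fixing $\ell_1$ and $\ell_2$. The function $\phi'$ is invariant under the pro-$p$ Iwahori subgroup $U_p$ of $\ell_3$. Let $P_A$ and $P_U$ be the averages over these groups. If $a$ moves $\ell_3$ modulo $p$, then $P_UaP_U$ has norm at most $\N p^{-1/2}$ on the kernel of $P_p$. Indeed, on functions of a nonzero vector $w$ modulo $p$, it averages over the $w'$ with $\det(w,w')$ a given unit, and two such lines meet in at most one point. Only $a\equiv\pm1$ in $A_p$ fix $\ell_3$. So $P_AP_U$ has norm $O(\N p^{-1/4})$ on that kernel. Writing
$$\phi'=\sum_{d\mid n_1}P_d\prod_{p\mid n_1/d}(1-P_p)\phi',$$
we see that the average of $\phi'$ over $\prod A_p$ has norm $O(T^C\N n_1^{-\delta})$.
\end{proof}

Let $r_S$ be the residue at $1$ of $\zeta_k$ with the Euler factors in $S$ removed. Put $\mu^S=\prod_{p\notin S}(1-1/\N p)\mu_p$. For a function $f$ on $\cY^0(k_S)\times\mathbb R_{>0}$, write $f_X(y)=f(y,\N\Theta(y)^{60}/X)$.

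\begin{theorem}\label{cong}
If $f$ has complexity $T$ and $\psi$ is a function on $\cY(\OO_S/q)$ bounded by $1$, then
$$\sum_{y\in\cY(\OO_S)}f_X(y)\psi(y)=\frac{r_S}{60}X\iint f\,|\omega|\,dt\int\psi\,d\mu^S+O\bigl((T\N q)^CX^{1-\delta}\bigr).$$
\end{theorem}

\begin{proof}
Fix $n$ and the local isomorphism classes $x$. Write $f(\cdot,\N n^{60}/X)$ as the integral along $G(k_S)$ of a function $\tilde f$ on $\HH(k_S)$ of complexity $T^C$. Regard $\psi$ as a function on $\prod\HH(\OO_p)$, and put $\phi(h')=\sum_{\gamma\in\HH(k)}(\tilde f\otimes\psi)(h'^{-1}\gamma)$. By unfolding, the points of type $x$ contribute $\vol(\Aut x)^{-1}\int_{[G]}\phi(gh)\,dg$. Let $m(n,\psi)$ be the integral of $\psi$ over $\{\Theta=n\}$ for the measure $\prod\mu_p$. By Lemma \ref{mix}, the points with $\Theta=n$ contribute
$$\N n^{60}\Bigl(m(n,\psi)\int f(\cdot,\N n^{60}/X)|\omega|+O\bigl((T\N q)^Cm(n,1)\N n_1^{-\delta}\bigr)\Bigr).$$

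The divisor $\Theta=0$ is reduced and geometrically irreducible. So the locus $v_p(\Theta)=e$ has measure $\N p^{-1}+O(\N p^{-3/2})$ for $e=1$. For $e\ge2$ it has measure $O(\N p^{-\max(2,e/C)})$, by resolution of singularities. Hence $\sum m(n,\psi)\N n^{-s}$ is the partial zeta function at $1+s$ times a series which converges absolutely, and is $O(\N q^C)$, for $\Re s\ge-\delta$. Counting ideals and summing by parts gives the main term, with a power saving. The same local bounds give a power saving in the sum of the errors.
\end{proof}

\section{A geometric sieve}

Let $\cY(T,X)$ be the set of $y\in\cY(\OO_S)$ of size at most $T$ with $X/T\le\N\Theta(y)^{60}\le XT$. The usual geometric sieve lets one coordinate run through a long interval, and we have no such coordinate. We use instead an auxiliary polynomial, together with recurrence.

\begin{theorem}\label{geo}
Let $Z\subset\cY$ be the closure of a closed substack of $\cY_k$ of codimension at least $2$, and let $\vartheta>0$. Call $y$ \emph{bad} if it lies on $Z$ modulo some prime of norm greater than $X^\vartheta$. There is $\delta>0$ such that, for $T\le X^\delta$, the set $\cY(T,X)$ has $O(X^{1-\delta})$ bad points.
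\end{theorem}

\begin{proof}
By the estimates just used, we may discard all $y$ for which $\Theta(y)$ is divisible by the square of a prime of norm greater than $X^\vartheta$. By \eqref{simple}, the remaining points reduce at all such primes into the open set $\cY^1$ where the bundle is $\cE_0$ or $\cE_\theta$.

\emph{An auxiliary polynomial.} On $\cY^1$ we have $H^1(\ad(1))=0$ and $H^0(\ad(-3))=0$. So restricting $H^0(\ad(1))$ to $z_1+z_2+2z_3$ defines an $\HH$-equivariant morphism $\iota$ from $\cY^1$ to a Grassmannian, and hence to a projective space. On $\cY^0$, the restrictions of the sections $a+bz$ determine the framings up to $G$, so $\iota$ is injective there. A point of $\cY(T',X)$ has denominators dividing $\Theta^C$. So for $T'\le X$ its image has height at most $X^C$.

Since $Z$ has codimension $2$, it contains neither of the two $\HH$-orbits in $\cY^1$. Hence there is a translation-stable space $V$ of regular functions on $\HH$, of finite dimension $e$, with the following property. For every geometric point $y$ of $\cY^1$ in large characteristic, a nonzero element of $V$ vanishes on $\{\gamma:y\gamma\in Z\}$. Call $\gamma_1,\dots,\gamma_r\in\HH(\OO_S)$ \emph{general} if no nonzero element of $V$ vanishes at $e$ of them.

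Let $d=\dim\cY$. Forms of degree $b$ span a space of dimension $\gg b^d$ on $\iota(\cY^1)$, and vanishing on a translate of $\iota(Z\cap\cY^1)$ imposes $O(b^{d-2})$ conditions. So some form $s$ of degree $O(\sqrt r)$ vanishes on all the $Z\gamma_i^{-1}$ but not on $\cY^1$. If the $\gamma_i$ have size at most $T'$, then by Cramer's rule we may take $s$ integral of height at most $T'^{C_r}$.

Suppose that the $\gamma_i$ are general, that $y\in\cY(T',X)$, and that every $y\gamma_i$ is bad. Let $T'$ be a small enough power of $X$. A prime of norm greater than $X^\vartheta$ serves for fewer than $e$ of the $y\gamma_i$, since otherwise it would divide a nonzero $e\times e$ determinant of norm at most $T'^C$. So at least $r/e$ such primes divide $s(\iota(y))$. If this value is nonzero, then $\vartheta r/e\le C\sqrt r$. We fix $r=r(\vartheta)$ so large that this is false. Then $s(\iota(y))=0$.

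Apply Theorem \ref{cong} modulo a prime whose norm is a small power of $X$. It shows that each such hypersurface contains $O(T'^CX^{1-\delta_1})$ points of $\cY(T',X)$, for a fixed $\delta_1>0$. There are $T'^{Cr}$ tuples. Call $y\in\cY(T',X)$ \emph{exceptional} if all $y\gamma_i$ are bad for some general tuple of size at most $T'$. For $T'=X^{\delta_2}$, with $\delta_2$ small and now fixed, there are thus $O(X^{1-\delta_1/2})$ exceptional points.

\emph{Recurrence.} Let $\mathcal M$ be the space of bundles $x\in\cU(\OO_S)$, with $\Theta(x)$ restricted as above, together with a trivialization over $k_S$. It is a finite union of spaces $[G]/\Aut x$, of total measure between constant multiples of $X$ and $XT$. The group $G(k_\infty)$ acts on it and preserves the measure. The framings of $m\in\mathcal M$ form a point of $\HH(k_S)/\HH(\OO_S)$. By Lemma \ref{mix}, these points are equidistributed with a power saving.

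Let $\Omega\subset\HH(k_S)$ be the set of points of size at most $T^C$, and call $m$ bad if it has a bad framing in $\Omega$. Each $m$ has at most $T^C$ framings in $\Omega$. Suppose that $T\le X^\delta$ and that there are more than $X^{1-\delta}$ bad points. Then the bad $m$ form a proportion $\beta\ge X^{-C\delta}$ of $\mathcal M$.

Choose a prime $l$, and a function $\chi\ge1_\Omega$ of complexity $T^C$. By strong approximation and the Howe--Moore theorem, $G(k_\infty)$ has no invariant vectors in $L^2_0([\HH])$. By property (T), for any $Q\ge2$ there is a probability measure $\nu$ on $G(k_\infty)$, supported in size $Q^C$, which acts on that space with norm at most $1/Q$. For a framing $y$ of $m$, put
$$\Delta(m)=\sum_{w\in\HH(\OO/l)}\Bigl|\int\sum_{\gamma\equiv w\ (l)}\chi(gy\gamma)\,d\nu(g)-\frac{I}{\#\HH(\OO/l)}\Bigr|,$$
where $I\le T^C$ is the mean of $\sum_\gamma\chi(y\gamma)$ over $\HH(k_S)/\HH(\OO_S)$. This does not depend on $y$. Its Haar mean is $O((T\N l)^C/Q)$. So its mean over $\mathcal M$ is
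$$O\bigl((T\N l)^C/Q+(TQ\N l)^CX^{-\delta_3}\bigr)$$
for a fixed $\delta_3>0$. Take $\N l$ to be a large fixed power of $X^\delta$, and $Q$ a large fixed power of $\N l$. For small enough $\delta$, we then have $\Delta\le1/\N l$ outside a proportion $o(\beta)$ of $\mathcal M$. The $m$ having an exceptional framing of size at most $(TQ)^C$ also form a proportion $o(\beta)$. On the other hand, $\nu\{g:gm\text{ is bad}\}\ge\beta/2$ for a proportion at least $\beta/2$ of all $m$. Choose such an $m$ outside both small sets.

Let $y$ be a framing of $m$ of size at most $(TQ)^C$. Let $\Gamma_0$ be the set of $\gamma\in\HH(\OO_S)$ such that $y\gamma$ is bad and $gy\gamma\in\Omega$ for some $g$ in the support of $\nu$. These $\gamma$ have size at most $(TQ)^C\le T'$. A hypersurface of bounded degree in $\HH$ meets a proportion $O(1/\N l)$ of the classes $w$. If it contained $\Gamma_0$, we would get $\beta\ll I/\N l+\Delta(m)$, which is false. So no such hypersurface contains $\Gamma_0$, and we may choose a general $r$-tuple from $\Gamma_0$, one element at a time. Then $y$ is exceptional, a contradiction.
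\end{proof}

\section{Maximality}

A framing determines three flags, so there is a smooth map $\cY\to\cX$. Let $\cY(\Sigma_p)\subset\cY(\OO_p)$ be the set where $R$ is the maximal order of an algebra in $\Sigma_p$. It is defined modulo a fixed power of $p$. Its complement lies in $\{p^2\mid D\}$, which has measure $O(\N p^{-2})$.

\begin{proposition}\label{sieve}
There are $\eta,\delta>0$ with the following property. Let $f\ge0$ have complexity $T\le X^\eta$. Suppose that $f_X$ is supported on $0<\N D\le2X$, and that it gives total weight $O(1)$ to the points above any one model over $\OO_S$. Then the sum of $f_X$ over the points which give $S_6$-fields and lie in $\cY(\Sigma_p)$ for all $p\notin S$ is
$$\frac{r_S}{60}X\iint f\,|\omega|\,dt\prod_{p\notin S}\Bigl(1-\frac1{\N p}\Bigr)\mu_p(\cY(\Sigma_p))+O(X^{1-\delta}).$$
\end{proposition}

\begin{proof}
Let $Q$ be a small fixed power of $X$, such that the errors in Theorem \ref{cong} are negligible when summed over moduli up to a suitable fixed power of $Q$. We choose $\eta$ afterwards. Let $q(y)$ be the product of the primes $p\notin S$ with $p^2\mid D(y)$. We first show that the points with $\N q(y)>Q$ have weight $O(X^{1-\delta})$.

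If $q(y)$ has a divisor of norm in $(Q,Q^7]$, then Theorem \ref{cong} bounds the weight by $O(T^CX^{1+\eps}/Q)$. Otherwise $q(y)$ is the product of an ideal $q_0$ of norm at most $Q$ and at least one prime of norm greater than $Q^6$. If $y$ lies outside $\cX^1$ modulo one of these large primes, we apply Theorem \ref{geo}.

In the remaining case, at each large prime $R$ is the product of a nonmaximal quadratic order and an \'etale algebra. Let $m$ be the index at these primes, so that $\N m>Q^6$. Given $K$ and $m$, there are at most $15$ models at each $p\mid m$. At $p\mid q_0$, by \eqref{localmass}, the sum of $|D/\Disc K_p|_p$ over the models of $K_p$ with $p^2\mid D$ is $O(\N p^{5-2})$. At all other primes the model is the maximal one. By Theorem \ref{cusp}, the number of models is therefore
$$\ll X^\eps\sum_{\N m>Q^6}\ \sum_{\N q_0\le Q}\ \sum_{\N\Disc K\ll X}\frac{X\,\N q_0^3}{\N m^2\,\N\Disc K}\ll X^{1+\eps}Q^{-2}.$$

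Now use inclusion--exclusion over the primes at which $y\notin\cY(\Sigma_p)$, keeping the moduli of norm at most $Q$. This is exact when $\N q(y)\le Q$, and is off by $O(X^\eps)$ otherwise. Theorem \ref{cong} gives the stated main term, since completing the Euler product costs $O(T^CX^{1+\eps}/Q)$.

It remains to remove the algebras whose Galois group is not $S_6$. Such a group misses a conjugacy class of $S_6$. By Theorem \ref{cong}, the events that Frobenius at $p$ lies in this class, for large $p$ with $\N p\le Q$, have densities bounded below and are pairwise independent up to negligible errors. By Chebyshev's inequality these algebras have weight $O(T^CX^{1+\eps}/Q)$.
\end{proof}

\section{Computation of volumes: proofs of Theorems \ref{main} and \ref{twin}}

We may suppose that each $\Sigma_v$, $v\in S$, consists of one algebra $K_v$. Put $X'=X\prod_{p\in S}|\Disc K_p|_p$ and $A=\prod_{v\in S}\#\Aut K_v$. We may also suppose that $0\le\varphi\le1$ and $\operatorname{Lip}\varphi\le1$.

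Choose $y_S\in\cP(k_S)$ above $(K_v)$ with $\Theta\ne0$. The map $m\mapsto y_Sm$ is a covering of degree $A$ from $M(k_S)$ to the points of $\cP(k_S)$ of this type. The $M$-torsor of a model over $\OO_S$ is trivial, since it has a Borel reduction and $\OO_S$ is principal. So each model of this type gives $A$ points of $M(k_S)/M(\OO_S)$. By Theorem \ref{par}, the shape of $K$ is read off from any of them through the first map $M\to\PGL_5$. That map is onto on adelic points, so it carries Haar measure to $\mu$. If $s(K)\le\eta$, then the Iwasawa decomposition gives these points representatives of size at most $X^{C\eta}$.

\emph{A weight counting each field once.} Let $N\subset M$ be the unipotent radical of the Borel subgroup, and let $\widetilde M$ be the simply connected cover of $M$. Choose a smooth compactly supported $f_0\ge0$ on $M(k_S)/N(k_S)$, supported above a small neighborhood of the base flag. The finitely many cosets of the image of $\widetilde M(k_S)$ are represented in the torus. So we can arrange that
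$$\sum_{\gamma\in M(\OO_S)/N(\OO_S)}f_0(m\gamma)$$
has mean $1$ on each $\widetilde M(k_S)$-orbit in $M(k_S)/M(\OO_S)$. This function is smooth and compactly supported. Let $\nu$ be a smooth probability density near the identity of $\widetilde M(k_\infty)$. Let $a$ lie on a regular ray in the torus which contracts flags towards the base flag, and put
$$f_a(m)=\int f_0(a^{-1}g^{-1}m)\,\nu(g)\,dg.$$
The flags in the support of $f_a$ stay in a fixed compact set on which $\Theta\ne0$. The sum $\sum_\gamma f_a(m\gamma)$ is bounded uniformly in $m$ and $a$. It is also a matrix coefficient of $a$. By exponential mixing, it equals $1+O(X^{-\eta})$ for $m$ of size at most $X^{C\eta}$, once $a$ has size $X^{C'\eta}$ with $C'$ large.

Push $f_a/A$ forward to $(\cP/N)(k_S)$. The map $\cY\to\cP/N$ is a torsor, over its image, under a unipotent subgroup $\mathbf N\subset\HH$. Multiply by a partition of unity for $\mathbf N(\OO_S)$. The first-order framing at $z_3$ trivializes the $M_3$-torsor, so we may multiply also by $\varphi$ of the shape. This gives a function $f^\flat$ on $\cY^0(k_S)$. Its flags range over a fixed compact set and its torus coordinates are at most $X^{C\eta}$, so it has complexity $X^{C\eta}$.

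All framings of a maximal order lie above $\cU$. So the total weight that $f^\flat$ gives to an $S_6$-field $K$ is $\varphi(\sh K)+O(X^{-\eta})$ if $s(K)\le\eta$, and it is $O(1)$ in all cases. By Theorem \ref{cusp}, replacing $\varphi(\sh K)$ by this weight changes the sum in Theorem \ref{main} by $O(X^{1-\delta})$.

\emph{The main term.} Let $\omega'$ be the gauge form on the locus $D\ne0$ of $\cY$ obtained from invariant forms on $M$, $N$ and $\mathbf N$. For $p\notin S$ we have
$$|D|_p\,|\omega'|_p=\mu_p=|\Theta|_p^{60}\,|\omega|_p.$$
Put $\Phi=\omega'/\omega$. By the product formula, $\N\Theta(y)^{60}=\N D(y)\,|\Phi(y)|_S$ for $y\in\cY(\OO_S)$ with $\Theta D\ne0$.

Let $w\ge0$ be a function on $(0,2]$ of complexity $X^{C\eta}$, and put $f(y,t)=f^\flat(y)\,w(t/|\Phi(y)|_S)$. Then $f_{X'}=f^\flat\cdot w(\N D/X')$, and
$$\iint f\,|\omega|\,dt=\int w\cdot\int f^\flat|\omega'|.$$
For small $\eta$ we may apply Proposition \ref{sieve}. The groups $N$ and $\mathbf N$ have Tamagawa number $1$, so their local volumes cancel and we omit them. By unfolding,
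$$\int f^\flat|\omega'|=\frac1A\vol\bigl(M(k_S)/M(\OO_S)\bigr)\int\varphi\,d\mu+O(X^{-\delta}).$$
By Theorem \ref{par} and \eqref{localmass}, we have $\mu_p(\cY(\Sigma_p))=m_p\vol(M(\OO_p))$. The product of all these volumes of $M$ is its Tamagawa number, which is $30$ \cite{Ono}. Therefore
$$\sum_K\varphi(\sh K)\,w\Bigl(\frac{\N\Disc K}X\Bigr)=\frac{30}{60}\,\frac{r_SX'}A\prod_{p\notin S}\Bigl(1-\frac1{\N p}\Bigr)m_p\int w\int\varphi\,d\mu+O(X^{1-\delta}),$$
where $K$ runs over the $S_6$-fields satisfying $\Sigma$. The coefficient of the two integrals is $c_\Sigma X$. Take $w$ just above and just below the indicator function of $[X^{-\eta},1]$, and bound the fields of smaller discriminant by Theorem \ref{cusp}. This proves Theorem \ref{main}.

The argument applies without change to a function $\varphi$ of both $\PP^4$-bundles. Suppose first that, for $p\notin S$, the set $\Sigma_p$ contains only algebras with $p^2\nmid\Disc$. Then by Theorem \ref{par} the second bundle gives $\sh K'$. The limiting measure comes from a probability measure on $(\PGL_5(k)\backslash\PGL_5(\A)/\PGL_5(\widehat\OO))^2$ which is invariant under $\SL_5(k_\infty)^2$. When the class number is prime to $5$ this group acts transitively, so the limit is $\mu\times\mu$. For a general acceptable $\Sigma$, Theorem \ref{main} shows that the fields whose discriminant is squarefree outside $S$ have relative density tending to $1$ as $S$ grows. This proves Theorem \ref{twin}.

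\end{document}
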